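\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}

\title[Gaussian measures and KdV-type equations]{A sharp dispersion threshold for the quasi-invariance of Gaussian measures under KdV-type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

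\begin{document}

\begin{abstract}
We study $\p_tu=i\omega(D)u+\p_xf(u)$ on the circle, where $f$ is a nonlinear polynomial and the group velocity $\omega'(\xi)$ has order $|\xi|^\alpha$. The data have the Gaussian law $\mu_s$ with covariance $|D|^{-2s}$. For every $s>2$, which is the whole range of the classical $H^{\frac32+}$ theory, we prove a dichotomy. If $\alpha>\frac12$, then $\mu_s$ is quasi-invariant. If $\alpha\le\frac12$, then at almost every time the law of the solution is singular with respect to $\mu_s$. The first case contains the generalized KdV, Benjamin--Ono and intermediate long wave equations. The second contains the Burgers equation and the Whitham equations with and without surface tension. For generalized KdV we obtain quasi-invariance for all $s>\frac32$, that is, whenever the energy is almost surely finite. The positive results adapt to derivative nonlinearities the combination of a Poincar\'e--Dulac normal form with the Bou\'e--Dupuis formula that Knezevitch used for the quintic Schr\"odinger equation.
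\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real solutions with zero mean, on $\T=\R/2\pi\Z$, of
\begin{equation}\label{E}
\p_tu=i\omega(D)u+\p_xf(u),\qquad u|_{t=0}=u_0,\tag{E}
\end{equation}
where $D=-i\p_x$ and $f(u)=\sum_{p=3}^Pa_pu^{p-1}$ is a nonzero real polynomial. The symbol $\omega$ is real, odd, and $C^2$ for large $\xi$. We assume that for some $\alpha\ge0$ and $c\in\R$,
\begin{equation}\label{H}
\xi^{-\alpha}\omega'(\xi)\to c,\quad \omega''(\xi)=O(\xi^{\alpha-1})\quad(\xi\to+\infty),\qquad c\ne0\ \text{ if }\alpha>0.\tag{H}
\end{equation}
The model case is $\omega=\xi|\xi|^\alpha$. The generalized KdV equations (gKdV) have $\alpha=2$. The Benjamin--Ono and intermediate long wave equations have $\alpha=1$, and the Whitham equation with surface tension has $\alpha=\frac12$. The Burgers, Burgers--Hilbert and Whitham equations satisfy \eqref{H} with $\alpha=0$.

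\medskip\noindent\textbf{Well-posedness for \eqref{E}:} Let $H^\sigma$ be the space of real functions with zero mean such that $\|u\|_{H^\sigma}^2=\sum_{k\ne0}|k|^{2\sigma}|u_k|^2<\infty$, where the $u_k$ are the Fourier coefficients. For $\sigma>\frac32$, the classical energy method \cite{BS,Kato,ABFS} applies whatever $\omega$ is. Each $u_0\in H^\sigma$ generates a unique maximal solution $\Phi(t)u_0$, continuous in $H^\sigma$ on an open interval $I(u_0)$. The lifespan is lower semicontinuous, the solution depends continuously on $u_0$, and it can be continued while its $H^\sigma$ norm is bounded. Since solutions may break down, we introduce, for a compact interval $I\ni0$,
\[
D_t=\{u_0:\ t\in I(u_0)\},\qquad X_{R,I}=\Big\{u_0:\ I\subset I(u_0),\ \sup_{t\in I}\|\Phi(t)u_0\|_{H^\sigma}\le R\Big\}.
\]
The set $D_t$ is open and contains $0$, and $\Phi(t):D_t\to D_{-t}$ is a homeomorphism.

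\medskip\noindent\textbf{Random Gaussian initial data and statement of the results:} Let $(g_k)_{k\ge1}$ be independent standard complex Gaussians with $\E|g_k|^2=1$, and let $g_{-k}=\overline{g_k}$. We call $\mu_s$ the law of
\[
\phi=\sum_{k\ne0}\frac{g_k}{|k|^s}e^{ikx}.
\]
Almost surely $\phi\in H^\sigma$ exactly when $\sigma<s-\frac12$, so the classical theory applies exactly when $s>2$. We fix $\sigma=s-\frac12-\eps$ with $\eps>0$ small, and regard $\mu_s$ as a measure on $H^\sigma$. It has full support, so $\mu_s(D_t)>0$ for all $t$.

Tzvetkov \cite{Tz} asked when a Hamiltonian flow preserves the null sets of such a measure, and answered the question for regularized long wave equations. There is now a large literature on Schr\"odinger and wave equations, where the nonlinearity contains no derivative; see \cite{OST,FT,ST,Kn,TV} and the references there. In the negative direction, quasi-invariance fails for several models without dispersion \cite{OST,CT,dSL} and for Schr\"odinger equations in high dimension \cite{Coe}.

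For \eqref{E}, the known results come from special structures and concern discrete sets of exponents. The Gibbs measure of gKdV gives $s=1$ \cite{Bo,CK}. Higher conservation laws give integer $s$ for KdV \cite{Zh} and half-integer $s$ for Benjamin--Ono \cite{TzV,DTV}; see \cite{LPSV} for the complex modified KdV equation. The closest result is due to Planchon, Tzvetkov and Visciglia \cite{PTV}, who treat gKdV for integer $s\ge2$ using modified energies built by integration by parts. We know of no result for gKdV with non-integer $s$, and of no positive result in the quasilinear regime $\alpha<1$. We determine how much dispersion is needed.

\begin{thm}\label{thmA}
Let $\alpha>\frac12$ and $s>2$. For every $t\in\R$, the measures $\Phi(t)_\#(\1_{D_t}\mu_s)$ and $\1_{D_{-t}}\mu_s$ are mutually absolutely continuous. In particular, $\mu_s$ is quasi-invariant whenever the flow is global. Moreover, for all $R$, $I$ and $\nu\in(0,1)$ there is $C$ such that, for $t\in I$ and all Borel sets $B$,
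\begin{equation}\label{quant}
\mu_s\big(X_{R,I}\cap\Phi(t)^{-1}B\big)\le C\mu_s(B)^{1-\nu}.
\end{equation}
\end{thm}

\begin{thm}\label{thmB}
Let $0\le\alpha\le\frac12$ and $s>2$. There is a Borel set $G$, depending only on $s$ and $\alpha$, with $\mu_s(G)=1$ and the following property. For $\mu_s$-almost every $u_0$, we have $\Phi(t)u_0\notin G$ for almost every $t\in I(u_0)$. In particular, $\Phi(t)_\#(\1_{D_t}\mu_s)\perp\mu_s$ for almost every $t$.
\end{thm}

For gKdV we can go down to the energy space. Let $F$ be a primitive of $f$. The assumption below covers all defocusing equations, and all $f$ of degree at most four. Under it the flow is global in $H^1$.

\begin{thm}\label{thmC}
Let $\omega=\xi^3$ and $F(u)\ge-C(1+|u|^5)$. For every $s>\frac32$, the measure $\mu_s$ is quasi-invariant, and \eqref{quant} holds with $X_{R,I}$ replaced by any ball of $H^1$.
\end{thm}

\medskip\noindent\textbf{Overview of the proofs and comments:} Here is a heuristic for the threshold. A wave of high frequency $\xi$ travels in the field $V=f'(u)$ and nearly conserves $\omega(\xi)+\xi V$. Its frequency therefore changes by a relative amount of order $|\xi|^{-\alpha}$, and so does the covariance of the field at that frequency. The Feldman--H\'ajek criterion then suggests equivalence precisely when $\sum k^{-2\alpha}<\infty$.

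For Theorems \ref{thmA} and \ref{thmC} we use the scheme of Knezevitch \cite{Kn}, which builds on Sun and Tzvetkov \cite{ST} and on Forlano and Tolomeo \cite{FT}. A normal form corrects the $H^s$ energy. The derivative of the corrected energy is evaluated at $\phi+h$ with $h\in H^s$, and only its highest-frequency factors are expanded. A bound that is subquadratic in $\|h\|_{H^s}$ then gives exponential integrability through the Bou\'e--Dupuis formula.

The derivative in the nonlinearity creates two difficulties. First, the second generation of the normal form has order $2s+1-\alpha$, which for $\alpha<1$ is worse than the term being removed. A symmetrization brings it down to $2s-\alpha$. As in \cite{HITW}, it matters that one corrects the energy and not the unknown. Second, for $\alpha\le1$, the terms whose two highest frequencies are opposite produce the divergent sum $\sum k^{-\alpha}$. These terms cancel exactly. This is an analogue of the cancellation found in \cite{ST}.

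For Theorem \ref{thmB} we build a statistic that vanishes under $\mu_s$ but detects $f'(u(t))$ along the flow. We approximate each frequency block by a linear evolution whose coefficient depends only on much lower frequencies of the data. This device comes from probabilistic well-posedness \cite{Br,DNY}. The block is then conditionally Gaussian, and the same normal form controls its covariance.

\medskip\noindent\textbf{Further remarks:} -- Theorem \ref{thmB} does not exclude a null set of exceptional times. Apart from Theorem \ref{thmC}, we do not treat $s\le2$.

\noindent-- If $u$ has mean $m$, then $u-m$ solves an equation of the form \eqref{E} with the same $\alpha$. By the theorems of Fubini and Kakutani, Theorems \ref{thmA} and \ref{thmB} therefore extend to the Gaussian measure with covariance $(1-\p_x^2)^{-s}$ and random mean.

\medskip\noindent\textbf{Organization of the paper:} Section \ref{sec2} collects the tools. Section \ref{sec3} performs the normal form reduction and states the energy estimate. Sections \ref{sec4} and \ref{sec5} deduce Theorem \ref{thmA}, and Section \ref{sec6} proves the energy estimate. Theorems \ref{thmC} and \ref{thmB} are proved in Sections \ref{sec7} and \ref{sec8}. The appendix contains the approximation of the flow.

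\section{Preliminaries}\label{sec2}

\subsection{Notations}
Fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We set $S_N=\chi(D/N)$, and $\pi_N$ is the sharp projector on $|k|\le N$. The closed ball of radius $R$ in $H^\sigma$ is $B_R$. Implicit constants may depend on $f,\omega,s,R,I$, but never on a frequency parameter.

For $p\ge3$ and $\vec k\in(\Z\setminus\{0\})^p$ with $k_1+\dots+k_p=0$, let $n_1\ge\dots\ge n_p$ be the $|k_j|$ in decreasing order. Note that $n_1\sim n_2$. We call $\vec k$ \emph{paired} if $k_i+k_j=0$ for some $i\ne j$ with $|k_i|=n_1$. A symbol $b$ defines the form
\[
\Lambda_p[b](u)=\sum_{k_1+\dots+k_p=0}b(\vec k)\,u_{k_1}\cdots u_{k_p}.
\]

\subsection{The symmetrized derivative and admissible forms}
Put $\theta(\xi)=\xi|\xi|^{2s}$, $\psi(\vec k)=\sum_j\theta(k_j)$ and $\beta=\min(\alpha,1)$.

\begin{defn}
The form $\Lambda_p[b]$ is \emph{admissible} if
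\begin{align}
|b(\vec k)|&\lesssim n_1^{2s-\beta}n_3^{1+\beta}&&\text{for all }\vec k,\label{A1}\\
|b(\vec k)|&\lesssim n_1^{2s-2}n_3^{3}&&\text{for paired }\vec k.\label{A2}
\end{align}
\end{defn}
Any symbol of size $O(n_3^{2s+1})$ is admissible.

Suppose that $\alpha>0$, and that $\xi,\xi'$ are large and of the same sign, with ratio in $[\frac14,4]$. Define
\[
q(\xi,\xi')=\frac{\theta(\xi)-\theta(\xi')}{\omega(\xi)-\omega(\xi')}
=\frac{\int_0^1\theta'(\xi'+\tau(\xi-\xi'))\,d\tau}{\int_0^1\omega'(\xi'+\tau(\xi-\xi'))\,d\tau}.
\]
Then $q(\xi,\xi')=q(\xi',\xi)=q(-\xi,-\xi')$, and \eqref{H} gives
\begin{equation}\label{qbound}
|q|+|\xi||\nabla q|\lesssim|\xi|^{2s-\alpha}.
\end{equation}

\subsection{Probabilistic toolbox}
The following consequence of the Bou\'e--Dupuis formula \cite{BD} is the real-valued form of \cite[Lemma 2.6]{FT}. It follows from that formula by bounding the $H^s$ norm of the integrated drift by its cost.

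\begin{lem}\label{BD}
If $\mathcal G$ is bounded and measurable on the range of $\pi_N$, then
\[
\log\int e^{\mathcal G(\pi_Nu)}d\mu_s\le\E\sup_{h\in H^s}\Big\{\mathcal G(\pi_N\phi+\pi_Nh)-\tfrac12\|h\|_{H^s}^2\Big\}.
\]
\end{lem}

We also use two standard facts \cite{Ja}. The first is square-root cancellation: if the coefficients $d(\vec k)$ vanish whenever some $k_i+k_j=0$, then
\begin{equation}\label{sqrt}
\E\Big|\sum d(\vec k)\,g_{k_1}\cdots g_{k_n}\Big|^2\le C_n\sum|d(\vec k)|^2 .
\end{equation}
The second is that all moments of a Hilbert-valued Gaussian polynomial of bounded degree are comparable. Hence, for a family of at most $N^C$ such polynomials $Z_j$, and all $r<\infty$,
\begin{equation}\label{max}
\big\|\max_j|Z_j|\big\|_{L^r}\lesssim_{r,\eps,C}N^\eps\max_j\|Z_j\|_{L^2}.
\end{equation}

\section{Poincar\'e--Dulac normal form reduction and energy estimates}\label{sec3}

\subsection{Truncated system}
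Let $\Phi_N$ be the flow of
\begin{equation}\label{EN}
\p_tu=i\omega(D)u+\p_xS_Nf(S_Nu).
\end{equation}
It is linear on the modes $|k|>2N$. On the other modes it is an ordinary differential equation that conserves the $L^2$ norm, so $\Phi_N$ is global. The next proposition is proved in the appendix.

\begin{prop}\label{approx}
Let $\sigma>\frac32$. Given $R$ and $I$, there are $R'$ and $N_0$ such that the following holds for $u_0\in X_{R,I}$, $N\ge N_0$ and $t\in I$:
\begin{enumerate}
\item $\Phi_N(t)u_0\in B_{R'}$, and $\|\Phi_N(t)u_0-\Phi(t)u_0\|_{L^2}\lesssim N^{1-\sigma}$;
\item $\pi_Nu_0\in X_{R',I}$, and $\|\Phi(t)\pi_Nu_0-\Phi(t)u_0\|_{L^2}\lesssim N^{-\sigma}$.
\end{enumerate}
\end{prop}

\subsection{Poincar\'e--Dulac normal form reduction}

\begin{prop}\label{NF}
Let $\alpha>\frac12$ and $s>2$. There are real functions $\cR_N$ and $Q_N$ such that, along solutions of \eqref{EN},
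\begin{equation}\label{NFid}
\frac d{dt}\Big(\frac12\|\pi_{2N}u\|_{H^s}^2+\cR_N(u)\Big)=Q_N(u).
\end{equation}
Each is a sum of admissible forms with symbols supported in $n_1\le2N$. The number, the degrees and the constants of these forms are bounded independently of $N$.
\end{prop}

\begin{proof}
Let $v=S_Nu$ and $\kappa(\xi)=\xi\chi(\xi/N)^2$. The function $\kappa$ is odd, and $|\kappa'|\lesssim1$. We have
\begin{equation}\label{veq}
\p_tv_k=i\omega(k)v_k+i\kappa(k)\sum_ra_r\sum_{m_1+\dots+m_{r-1}=k}v_{m_1}\cdots v_{m_{r-1}} .
\end{equation}
All forms below are evaluated at $v$. Returning to $u$ multiplies their symbols by $\prod\chi(k_j/N)$, which preserves admissibility. We write $\equiv$ for equality modulo admissible forms.

\emph{Step 1: the correction.} By \eqref{EN} and symmetrization,
\begin{equation}\label{first}
\frac d{dt}\frac12\|\pi_{2N}u\|_{H^s}^2=-i\sum_pa_p\Lambda_p[\theta(k_1)]=-i\sum_p\frac{a_p}p\Lambda_p[\psi].
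\end{equation}
Fix $\eta>0$ small in terms of $P$ and $\omega$, and set
\[
\cH_p=\Big\{\max_{j\ge3}|k_j|\le\eta\min(|k_1|,|k_2|)\Big\}.
\]
On $\cH_p$, the numbers $k_1$ and $-k_2$ have the same sign, nearly equal size, and modulus at least $1/\eta$. So $q(k_1,-k_2)$ is defined there.

The $p(p-1)/2$ permuted copies of $\cH_p$ are disjoint. Outside them $n_3\gtrsim n_1$, so $\psi=O(n_3^{2s+1})$. On $\cH_p$ we have $\psi=\theta(k_1)+\theta(k_2)+O(n_3^{2s+1})$. With $c_p=a_p(p-1)/2$, it follows that
\begin{equation}\label{main}
\frac d{dt}\frac12\|\pi_{2N}u\|_{H^s}^2\equiv-i\sum_pc_p\Lambda_p\big[\1_{\cH_p}(\theta(k_1)+\theta(k_2))\big].
\end{equation}
Define
\[
\cR_N=\sum_pc_p\Lambda_p[b_p],\qquad b_p=\1_{\cH_p}\1_{k_1+k_2\ne0}\,q(k_1,-k_2).
\]
It is real because $b_p$ is real and even. It is admissible by \eqref{qbound}, since $b_p$ vanishes on paired tuples.

\emph{Step 2: the linear terms.} The linear part of \eqref{veq} contributes $i\sum_pc_p\Lambda_p[b_p\sum_j\omega(k_j)]$ to $\frac d{dt}\cR_N$. The terms $j=1,2$ cancel \eqref{main} exactly. The other terms vanish on paired tuples, and their symbol is $O(n_1^{2s-\alpha}n_3^{1+\alpha})$. They are admissible because $\beta\le\alpha$.

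In the nonlinear terms, one frequency $k_j$ is replaced by inputs $m_1,\dots,m_{r-1}$, and the symbol is a multiple of $b_p\kappa(k_j)=O(|k_1|^{2s+1})$. From now on the $n_i$ refer to all $p+r-2$ inputs. Any region where $n_3\gtrsim|k_1|$ is therefore admissible.

\emph{Step 3: the case $j\ge3$.} If some $|m_i|\ge\min(|k_1|,|k_2|)$, then $n_3\gtrsim|k_1|$. Otherwise $k_1$ and $k_2$ are the two largest inputs. The tuple is then not paired, and the symbol is $O(n_1^{2s-\alpha}n_3)$. These terms are admissible.

\emph{Step 4: the case $j\in\{1,2\}$.} The two contributions are equal, so take $j=2$. The largest $m_i$, which we call $m$, satisfies $|m|\gtrsim|k_1|$. Modulo admissible forms, we may thus restrict to the region where all inputs other than $k:=k_1$ and $m$ have modulus at most $\frac\eta4\min(|k|,|m|)$. There the condition $(k_1,\dots,k_p)\in\cH_p$ is automatic.

The low inputs form two groups: $k_3,\dots,k_p$, with sum $\ell$, and the remaining $r-2$ inputs $m_i$, with sum $\ell'$. We have $k_2=-k-\ell$ and $m=-k-\ell-\ell'$. Counting the $r-1$ positions of $m$, we find the symbol
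\[
-4ic_pc_r\1_{\ell\ne0}\,q(k,k+\ell)\kappa(k+\ell).
\]
The region and the monomial are symmetric in $k$ and $m$. Averaging over their exchange replaces the symbol by $-2ic_pc_r\1_{\ell\ne0}\Delta$, where
\[
\Delta=q(k,k+\ell)\kappa(k+\ell)-q(k+\ell',k+\ell+\ell')\kappa(k+\ell+\ell'-\ell).
\]
The last argument equals $k+\ell'$. By \eqref{qbound} and the mean value theorem,
\[
|\Delta|\lesssim|k|^{2s-\alpha}(|\ell|+|\ell'|)\lesssim n_1^{2s-\beta}n_3 ,
\]
which gives \eqref{A1}. The paired tuples are those with $\ell'=-\ell$, and on them
\[
\Delta=q(k,k+\ell)\kappa(k+\ell)-q(k,k-\ell)\kappa(k-\ell)
\]
is odd in $\ell$. Exchange the two groups of low inputs, together with the indices $p$ and $r$. This preserves the monomial, the region and $c_pc_r$, and it changes $\ell$ into $-\ell$. Hence the paired terms add up to zero once we sum over $p$ and $r$. After deleting them we are left with admissible forms.
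\end{proof}

\subsection{Exponential integrability}
The following estimate is proved in Section \ref{sec6}.

\begin{prop}\label{expint}
Let $\alpha>\frac12$ and $s>2$. For all $\lambda,R>0$,
\[
\sup_N\int_{B_R}e^{\lambda(|\cR_N|+|Q_N|)}\,d\mu_s<\infty .
\]
\end{prop}

\section{Transport of Gaussian measures by the truncated flow}\label{sec4}

Let $d\rho_N=e^{-\cR_N}d\mu_s$.

\begin{prop}\label{cov}
If \eqref{NFid} holds, then for every Borel set $A$,
\[
\rho_N(\Phi_N(t)A)=\int_A\exp\Big(-\int_0^tQ_N(\Phi_N(\tau)u)\,d\tau\Big)d\rho_N(u).
\]
\end{prop}

\begin{proof}
On the modes $k>2N$, the flow rotates each $u_k$ and so preserves the Gaussian law. On the modes $1\le k\le2N$, equation \eqref{EN} reads $\p_tu_k=ik\,\p H/\p\overline{u_k}$, where
\[
H=\sum_{k=1}^{2N}\frac{\omega(k)}k|u_k|^2+\frac1{2\pi}\int_\T F(S_Nu)\,dx .
\]
Since $H$ is real, this vector field has zero divergence, and its flow preserves Lebesgue measure. On these modes, the density of $\rho_N$ is a constant multiple of $\exp(-\frac12\|\pi_{2N}u\|_{H^s}^2-\cR_N(u))$. The formula follows by a change of variables and \eqref{NFid}.
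\end{proof}

\section{Proof of the quasi-invariance}\label{sec5}

The next lemma is a form of the argument of \cite{Tz}.

\begin{lem}\label{soft}
Assume \eqref{NFid}. Let $\mathcal B$ be a Borel set, bounded in $L^2$, on which
\[
\sup_N\int_{\mathcal B}e^{\lambda(|\cR_N|+|Q_N|)}d\mu_s<\infty\quad\text{for all }\lambda .
\]
If $A$ is Borel and $\Phi_N(\tau)A\subset\mathcal B$ for all $\tau\in I$, then for $t\in I$ and $\nu\in(0,1)$,
\[
\mu_s(A)\le C\mu_s(\Phi_N(t)A)^{1-\nu},
\]
with $C$ independent of $N$, $A$ and $t$.
\end{lem}

\begin{proof}
We may assume that $\mu_s(A)>0$. Set $J(\tau)=\rho_N(\Phi_N(\tau)A)>0$ and $C_\lambda=\sup_N\int_{\mathcal B}e^{\lambda|Q_N|}d\rho_N$, so that $J\le C_\lambda<\infty$. Proposition \ref{cov} and the group property give $J'=-\int_{\Phi_N(\tau)A}Q_N\,d\rho_N$. By Jensen's inequality,
\[
|J'|\le\lambda^{-1}J\log(C_\lambda/J).
\]
Thus $y=\log(C_\lambda/J)\ge0$ satisfies $|y'|\le y/\lambda$. With $\vartheta=e^{-|I|/\lambda}$, we obtain $y(0)\ge\vartheta y(t)$, that is,
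\[
J(0)\le C_\lambda^{1-\vartheta}J(t)^{\vartheta}.
\]
Here $\vartheta\to1$ as $\lambda\to\infty$. For subsets $A'$ of $\mathcal B$ and any $\nu'>0$, H\"older's inequality gives $\mu_s(A')\lesssim\rho_N(A')^{1-\nu'}$ and $\rho_N(A')\lesssim\mu_s(A')^{1-\nu'}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $O$ be open in $L^2$, and let $A_N=X_{R,I}\cap\Phi_N(t)^{-1}O$. By Propositions \ref{approx} and \ref{expint}, Lemma \ref{soft} applies with $\mathcal B=B_{R'}$ for $N\ge N_0$. It gives $\mu_s(A_N)\le C\mu_s(O)^{1-\nu}$.

By Proposition \ref{approx}, every point of $X_{R,I}\cap\Phi(t)^{-1}O$ lies in $A_N$ for all large $N$. Fatou's lemma yields \eqref{quant} for $B=O$. Outer regularity of $\mu_s$ on $L^2$ extends it to all Borel sets.

Now let $I$ be the interval between $0$ and $t$. Since $D_t=\bigcup_RX_{R,I}$, we get $\Phi(t)_\#(\1_{D_t}\mu_s)\ll\1_{D_{-t}}\mu_s$. The same statement at time $-t$, pushed forward by $\Phi(t)$, is the converse.
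\end{proof}

\section{Exponential integrability of the energy functionals}\label{sec6}

\begin{lem}\label{key}
Let $\beta>\frac12$ and $s>2$, and let $\cF=\Lambda_p[b]$ be admissible with $b$ supported in $n_1\le2N$. There are $\vartheta>0$ and a random variable $Y\ge0$ with the following property. Whenever $u=\pi_{2N}(\phi+h)\in B_R$,
\[
|\cF(u)|\lesssim1+Y+Y\|h\|_{H^s}+\big(R+\|\phi\|_{H^\sigma}\big)^{1+\vartheta}\|h\|_{H^s}^{2-\vartheta}.
\]
The constants, $\vartheta$ and $\E Y^2$ are controlled by $p$, $s$, $\beta$, $R$ and the admissibility constants alone.
\end{lem}

\begin{proof}
We may replace $\phi$ and $h$ by their projections. Put $A=R+\|\phi\|_{H^\sigma}$, so that $\|h\|_{H^\sigma}\le A$. After splitting the sum and relabelling, we may assume that $|k_1|\ge\dots\ge|k_p|$. Consider a dyadic block $|k_1|\sim L$, $|k_3|\sim M$ with $M\le L$. It suffices to prove the bound on each block with an extra negative power of $L$. We use throughout
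\[
\sum_{|k|\gtrsim L}|u_k|^2\lesssim L^{-2\sigma},\qquad\sum_{|k|\gtrsim L}|u_k|\lesssim L^{\frac12-\sigma}.
\]

\emph{The pairing contribution.} If $k_1+k_2=0$, then $k_3+\dots+k_p=0$, and so $|k_4|\sim M$. By \eqref{A2} and Young's inequality, these terms contribute at most a constant times
\[
L^{2s-2-2\sigma}M^{3-2\sigma}\lesssim L^{-1+2\eps}.
\]

\emph{Four high frequencies.} By \eqref{A1}, the terms with $|k_4|\ge|k_1|/p$ contribute at most a constant times
\[
L^{2s+1}L^{-2\sigma}L^{1-2\sigma}=L^{4-2s+4\eps}.
\]
The exponent is negative because $s>2$.

\emph{The remaining terms.} No two of $k_1,k_2,k_3$ are now opposite. Indeed, if $k_1+k_3=0$ or $k_2+k_3=0$, then $|k_4+\dots+k_p|=|k_1|$, which is impossible for $p=3$ and forces $|k_4|\ge|k_1|/p$ otherwise.

Since $\sum|u_k|\lesssim1$, it is enough to bound, uniformly over the $O(L^p)$ choices of $(k_4,\dots,k_p)$, the trilinear sums
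\[
\cT=\sum_{k_1+k_2+k_3=\mathrm{const}}d(k_1,k_2,k_3)\prod_{j=1}^3\big(g_{k_j}+|k_j|^sh_{k_j}\big).
\]
The coefficient $d$ is deterministic, it has $O(LM)$ nonzero values, and $|d|\lesssim\gamma:=L^{-\beta}M^{1+\beta-s}$. Hence
\begin{equation}\label{delta}
\|d\|_{\ell^2}\lesssim\gamma(LM)^{\frac12}=L^{\frac12-\beta}M^{\frac32+\beta-s}\le L^{-c_0},
\end{equation}
where $c_0=\min(\beta-\frac12,s-2)>0$. We expand the product and count the factors $h$.

\emph{No factor $h$.} By \eqref{sqrt} and \eqref{delta}, this term has $L^2(\mathbb P)$ norm $O(L^{-c_0})$.

\emph{One factor $h$}, say in position $j$. By Cauchy--Schwarz, the term is at most $Z\|h\|_{H^s}$, where $Z$ is the $\ell^2_{k_j}$ norm of $\sum d\prod_{i\ne j}g_{k_i}$. Again $\|Z\|_{L^2(\mathbb P)}\lesssim L^{-c_0}$.

In both cases, taking the maximum over $(k_4,\dots,k_p)$ costs only $L^\eps$ by \eqref{max}. We let $Y$ be the sum of these maxima over all blocks.

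\emph{At least two factors $h$.} On frequencies $|k|\lesssim L$, the sequences $g_k$ and $|k|^sh_k$ have $\ell^2$ norm $O(L^{\frac12+\eps}A)$. We use this bound for the third factor, and to the power $\vartheta$ for one of the factors $h$. Young's inequality, with the $k_3$ factor placed in $\ell^1$, bounds the term by a constant times
\[
\gamma M^{\frac12}\big(L^{\frac12+\eps}A\big)^{1+\vartheta}\|h\|_{H^s}^{2-\vartheta}
\le L^{-c_0+\eps+\vartheta}A^{1+\vartheta}\|h\|_{H^s}^{2-\vartheta}.
\]
It remains to take $\eps$ and $\vartheta$ smaller than $c_0/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{expint}]
By Proposition \ref{NF} and H\"older's inequality, it suffices to treat one admissible form $\cF$. Apply Lemma \ref{BD} to $\mathcal G=\lambda|\cF|\1_{B_R}$, and note that $u\in B_R$ implies $\pi_{2N}u\in B_R$. Lemma \ref{key} and Young's inequality give
\[
\log\int_{B_R}e^{\lambda|\cF|}d\mu_s\lesssim\E\Big[\lambda(1+Y)+\lambda^2Y^2+\big(\lambda A^{1+\vartheta}\big)^{2/\vartheta}\Big].
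\]
This is bounded uniformly in $N$, since $\|\phi\|_{H^\sigma}$ has moments of all orders.
\end{proof}

\section{The generalized KdV equations in the energy space}\label{sec7}

We now prove Theorem \ref{thmC}, so $\omega=\xi^3$ and $s>\frac32$. Here we divide by the full resonant function $\Omega=\sum_jk_j^3$, and we use only a cut-off in $H^1$. By convention, $n_j=0$ for $j>p$.

\subsection{The normal form}
We first prove an inequality of a type familiar from \cite{CKSTT}:
\begin{equation}\label{psi}
|\psi|\lesssim n_1^{2s-2}\big(|\Omega|+n_4^2n_5\big).
\end{equation}
For four real numbers with zero sum, use the variables $x=k_1+k_2$, $y=k_1+k_3$, $z=k_1+k_4$. Then $\Omega=3xyz$. The function $\psi$ vanishes when $xyz=0$, and $\p_x\p_y\p_z\psi=\frac18\sum\theta'''(k_j)$. Hence $|\psi|\lesssim n_1^{2s-2}|xyz|$. This covers $p\le4$. For $p\ge5$, add the $p-4$ smallest frequencies to the fourth largest one. This changes $\psi$ by $O(n_4^{2s}n_5)$ and $\Omega$ by $O(n_4^2n_5)$, which proves \eqref{psi}.

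Let $b_p=\1_{|\Omega|>n_4^2n_5}\,\psi/\Omega$, so that $b_p=O(n_1^{2s-2})$. Set $\cR_N=\sum_p\frac{a_p}p\Lambda_p[b_p](v)$, with $v=S_Nu$. By \eqref{veq} and \eqref{first}, the identity \eqref{NFid} holds with
\[
Q_N=-i\sum_p\frac{a_p}p\Lambda_p\big[\1_{|\Omega|\le n_4^2n_5}\psi\big](v)
+i\sum_{p,r}a_pa_r\Lambda_{p+r-2}\big[\kappa(k_1)b_p(k_1,\dots,k_p)\big](v),
\]
where $k_1=m_1+\dots+m_{r-1}$ in the second sum.

We claim that, for any fixed $a\in(0,\frac12)$, all these forms can be written with symbols satisfying
\begin{align}
|b|&\lesssim n_1^{2s-\frac12-a}\prod_{j\ge3}n_j^{\frac12+a}&&\text{for all }\vec k,\label{B1}\\
|b|&\lesssim n_1^{2s-\frac32}n_3^2\prod_{j\ge5}n_j^{\frac12}&&\text{for paired }\vec k.\label{B2}
\end{align}
The products run over the inputs that are present. The claim is clear for $\cR_N$.

The resonant symbol is $O(n_1^{2s-2}n_3n_4n_5)$ by \eqref{psi}, which gives \eqref{B1}. On a paired tuple, the pair drops out of both $\psi$ and $\Omega$. Applying \eqref{psi} to the other frequencies gives $|\psi|\lesssim n_3^{2s}n_5$, and hence \eqref{B2}.

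The second-generation symbol is $O(n_1^{2s-1})$. This gives \eqref{B1}, and it gives \eqref{B2} when $n_3^2\gtrsim n_1$. Consider then a tuple with a pair $k,-k$ of size $n_1$, and with $n_3^2\ll n_1$. If both members of the pair are among the $m_i$, or both are among $k_2,\dots,k_p$, then $|k_1|\lesssim n_3$. The symbol is then $O(n_1^{2s-2}n_3)$.

Otherwise, say $k_2=k$ and $m_1=-k$. Then $k_1=-k-\ell$ with $\ell=k_3+\dots+k_p$. Averaging over $k\mapsto-k$ replaces the symbol by
\[
\tfrac12\kappa(k)\big[b_p(k-\ell,-k,k_3,\dots)-b_p(-k-\ell,k,k_3,\dots)\big]+O(n_1^{2s-2}n_3).
\]
If $\ell=0$, the bracket vanishes because $b_p$ is symmetric. If $\ell\ne0$, then at both arguments
\[
\Omega=-3\ell k^2\big(1+O(n_3/n_1)\big),\qquad\psi=-(2s+1)\ell|k|^{2s}\big(1+O(n_3/n_1)\big),
\]
where we used $n_3^2\ll n_1$. Both arguments are thus non-resonant, and the bracket is $O(n_1^{2s-3}n_3)$. This proves \eqref{B2}.

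\subsection{Exponential integrability}
Let $\cF$ satisfy \eqref{B1} and \eqref{B2}, with $a$ so small that $1+2a<s-\frac12$. Let $u=\pi_{2N}(\phi+h)$ satisfy $\|u\|_{H^1}\le R$, and replace $\phi,h$ by their projections. Put
\[
A=1+R+\|\phi\|_{H^{1+2a}}+\|\phi\|_{H^{s-3/4}} .
\]
Then $\|h\|_{H^1}\le A$. Interpolation between $H^1$ and $H^s$ gives
\[
W:=\sum_k|k|^{\frac12+a}|u_k|\lesssim A(1+\|h\|_{H^s})^{\frac{2a}{s-1}},\qquad
\|h\|_{H^{s-1/4}}^2\le A^\vartheta\|h\|_{H^s}^{2-\vartheta},
\]
where $\vartheta=\frac1{2(s-1)}<1$.

Order the frequencies as in Section \ref{sec6}. If $k_1+k_2=0$, then $n_3\sim n_4$. By \eqref{B2}, these terms contribute $O(\|u\|_{H^{s-3/4}}^2R^2W^{p-4})$.

For the other terms, fix a block $|k_1|\sim L$ and the values $k_3,\dots,k_p$. By \eqref{B1}, the sum over these values costs $W^{p-2}$. What remains is the maximum of $O(L^p)$ unpaired bilinear sums in $g_k+|k|^sh_k$, with coefficients $O(L^{-\frac12-a})$.
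\begin{itemize}
\item By \eqref{sqrt} and \eqref{max}, the terms without $h$ have all moments $O(L^{-a/2})$.
\item The terms with one $h$ are $O\big(L^{-a}\cdot L^{-\frac12}\|g\|_{\ell^2(|k|\lesssim L)}\|h\|_{H^s}\big)$.
\item The terms with two $h$ are $O(L^{-a}\|h\|_{H^{s-1/4}}^2)$.
\end{itemize}
Summing over $L$, we obtain
\[
|\cF(u)|\le Y\,(1+\|h\|_{H^s})^{2-\vartheta+\frac{2ap}{s-1}},
\]
where all moments of $Y$ are bounded uniformly in $N$. For small $a$ the exponent is less than $2$. Lemma \ref{BD} then gives the conclusion of Proposition \ref{expint} on every ball of $H^1$.

\begin{proof}[Proof of Theorem \ref{thmC}]
The flow $\Phi_N$ conserves $\|u\|_{L^2}$ and $\int\frac12u_x^2+F(S_Nu)$. By the assumption on $F$ and the Gagliardo--Nirenberg inequality, it maps a ball of $H^1$ into a larger ball, uniformly in $N$ and $t$.

For $u_0\in H^1$, the Arzel\`a--Ascoli theorem shows that $\Phi_N(\cdot)u_0$ is relatively compact in $C(I;H^{3/4})$. Every limit point solves \eqref{E}. Molinet and Tanaka \cite{MT} proved that gKdV on $\T$ is unconditionally locally well-posed in $H^r$ for $r\ge\frac23$. In particular, solutions in $C(I;H^{3/4})$ are unique, and so $\Phi_N(t)u_0\to\Phi(t)u_0$ in $L^2$.

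The argument of Section \ref{sec5} now applies, with balls of $H^1$ in place of $X_{R,I}$ and $B_{R'}$.
\end{proof}

\section{Proof of the singularity}\label{sec8}

In this section $0\le\alpha\le\frac12$ and $s>2$. We take $\eps\le\frac{s-2}{10}$, and we define $\delta\in(0,\frac14)$ by
\[
\delta':=\delta(\sigma+1)=\tfrac{s-2}4 .
\]
Sequences and matrices are indexed by $k\ge1$, and a real function with zero mean is identified with its positive modes. The parameter $N$ is dyadic. We write $\1_N$ for the projector on $[N/4,4N]$, and $P_N$ for the restriction of $S_N-S_{N/2}$ to positive frequencies. Finally, $C_0=\operatorname{diag}(k^{-2s})$.

\subsection{The set $G$}
Fix a nonzero function $0\le\varphi_0\in C_c^\infty((\frac12,2))$, and let $\Psi=\{\varphi_0,\ \xi^\alpha\varphi_0,\ \xi\varphi_0'\}$. For $\varphi\in\Psi$, $\ell\in\Z$ and a matrix $X$, define
\[
\tr_N^{\ell,\varphi}X=N^{2s+\alpha-1}\sum_k\varphi(k/N)X_{k+\ell,k}
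\]
if $|\ell|\le N/4$, and $\tr_N^{\ell,\varphi}X=0$ otherwise. Set
\[
y_N^{\ell,\varphi}(u)=\tr_N^{\ell,\varphi}\big((u_k\overline{u_{k'}})_{k,k'}-C_0\big).
\]
Let $w$ be a centered circular complex Gaussian sequence with covariance $C$, and suppose that $\|\1_NC\1_N\|_{\ell^2\to\ell^2}\lesssim N^{-2s}$. Wick's formula gives
\begin{equation}\label{wick}
\E y_N^{\ell,\varphi}(w)=\tr_N^{\ell,\varphi}(C-C_0),\qquad\operatorname{Var}y_N^{\ell,\varphi}(w)\lesssim N^{2\alpha-1}\le1 .
\end{equation}
This variance bound is where the condition $\alpha\le\frac12$ is decisive. Let $N_j=2^{3^j}$ and
\[
G=\Big\{u:\ \frac1J\sum_{j=1}^Jy_{N_j}^{\ell,\varphi}(u)\to0\ \text{ for all }\ell\in\Z,\ \varphi\in\Psi\Big\}.
\]
The variables $y_{N_j}^{\ell,\varphi}(\phi)$ are independent, centered and bounded in $L^2$. Hence $\mu_s(G)=1$.

\subsection{A conditionally Gaussian approximation}
Let $\zeta(k,k')=\chi\big(100\frac{k-k'}{k+k'}\big)$. We use the following version of Bony's paraproduct \cite{Bony}:
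\[
(T_Vw)_k=\sum_{k'\ge1}\zeta(k,k')V_{k-k'}w_{k'} .
\]
The matrix $T_V$ is Hermitian when $V$ is real. The bilinear symbol of $P_NT_Vw$ is a dilate of a fixed function in $C_c^\infty(\R^2)$. Its kernel is therefore bounded in $L^1$, and
\begin{equation}\label{para}
\|P_NT_Vw\|_{L^2}\lesssim\|V\|_{L^2}\sum_{M\sim N}\|P_Mw\|_{L^\infty}.
\end{equation}

Fix $R$ and $I$, and let $R'$ be as in Proposition \ref{approx}. Put $K=N^{1-\delta}$ and $\cF_K=\sigma(g_k:k\le K)$. Define
\[
V^N(t)=f'(\Phi(t)\pi_K\phi)\quad\text{if }\pi_K\phi\in X_{R',I},\qquad V^N=0\quad\text{otherwise}.
\]
This field is $\cF_K$-measurable. Since $\sigma>\frac32\ge1+\alpha$, it satisfies the deterministic bounds
\begin{equation}\label{Vb}
\sum_n\langle n\rangle^{2\sigma}|V_n^N|^2+\sum_n\langle n\rangle|V_n^N|+\|\p_tV^N\|_{L^2}\lesssim1 .
\end{equation}
Let $U(t,\tau)$ be the propagator of $\p_tw=\cA w$, where $\cA=i\omega(k)+ikT_{V^N}$.

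Let $m>0$ be a weight such that $\log m$ is a Lipschitz function of $\log k$. Along this flow,
\[
\frac d{dt}\|mw\|_{\ell^2}^2=i\sum_{k,k'}\big(km(k)^2-k'm(k')^2\big)\zeta(k,k')V^N_{k-k'}w_{k'}\overline{w_k}.
\]
On the support of $\zeta$, the bracket is $O(|k-k'|m(k)m(k'))$. By \eqref{Vb} and Schur's test,
\begin{equation}\label{Ub}
\|mU(t,\tau)w\|_{\ell^2}\lesssim\|mw\|_{\ell^2}\qquad(t,\tau\in I).
\end{equation}
The constant depends on $m$ only through its Lipschitz constant. These estimates also construct $U$ by Galerkin approximation. They show that $U$ preserves rapidly decreasing sequences, and the matrix identities below are understood as identities of forms on such sequences.

Let $\Pi$ be the projector on $K<k\le N^2$, and set $w^N(t)=U(t,0)\Pi\phi$. Given $\cF_K$, this is a centered circular Gaussian sequence with covariance $U\Pi C_0U^*$, where $U=U(t,0)$. By \eqref{Ub} with $m=k^s$, it satisfies the hypothesis of \eqref{wick}.

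\begin{lem}\label{close}
Almost surely on $\{\phi\in X_{R,I}\}$, the solution $u(t)=\Phi(t)\phi$ satisfies, for all $\ell$ and $\varphi$,
\[
\sup_{t\in I}\big|y_N^{\ell,\varphi}(u(t))-y_N^{\ell,\varphi}(w^N(t))\big|\to0\qquad(N\to\infty).
\]
\end{lem}

\begin{proof}
In this proof, constants may depend on $\phi$. By \eqref{Ub} and duality, $P_Nw^N(t,x)$ has conditional variance $O(N^{1-2s})$. Gaussian moment bounds and Bernstein's inequality give $\E\|P_Nw^N(t)\|_{L^\infty}\lesssim N^{\frac12-s+\eps/2}$. Multiplying by $N^\sigma$ and summing over dyadic $N$, we find that almost surely
\begin{equation}\label{wsup}
\|P_Nw^N\|_{L^1_IL^\infty}\lesssim N^{-\sigma}.
\end{equation}

Suppose that, for some $r\in[\sigma-\frac12,\sigma]$,
\begin{equation}\label{hyp}
\|P_Nu\|_{L^1_IL^\infty}\lesssim N^{-r}\quad\text{for all }N .
\end{equation}
This holds for $r=\sigma-\frac12$ by Bernstein's inequality. Let $V=f'(u)$. On positive frequencies,
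\[
\p_tu=\cA u+ikT_{V-V^N}u+ik\big(f(u)-T_Vu\big).
\]
For large $N$, Proposition \ref{approx} gives $\|V-V^N\|_{L^2}\lesssim K^{-\sigma}$. By \eqref{para},
\[
\|P_M\,kT_{V-V^N}u\|_{L^1_IL^2}\lesssim K^{-\sigma}M^{1-r}.
\]

To estimate $P_M(f(u)-T_Vu)$, split every factor $u$ as $S_{c_1M}u+u^{\rm hi}$, where $c_1$ is a small dyadic constant. The terms without $u^{\rm hi}$ vanish by their frequency support. The terms with exactly one $u^{\rm hi}$ cancel, because $\zeta=1$ on the frequencies involved. In the other terms, we place one factor $u^{\rm hi}$ in $L^2$ and another in $L^\infty$, using \eqref{para} for the paraproduct. This gives
\[
\|P_M\,k(f(u)-T_Vu)\|_{L^1_IL^2}\lesssim M^{1-\sigma-r}.
\]

Next, \eqref{Ub} with $m=1$ gives $\|U\pi_{N^2}^\perp\phi\|_{\ell^2}\lesssim N^{-2\sigma}$. With $m=k^a$ and $a$ large, it gives
\[
\|\1_NU\pi_K\phi\|_{\ell^2}\lesssim(K/N)^a\lesssim N^{-2\sigma}.
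\]
We apply Duhamel's formula, using \eqref{Ub} with $m=k^{r-1-\delta}$ for the first source term and $m=k^{\sigma+r-1-\delta}$ for the second. The result is
\begin{equation}\label{err}
\sup_{t\in I}\|\1_N(u-w^N)\|_{\ell^2}\lesssim N^{1-\sigma-r+\delta'}.
\end{equation}

By \eqref{wsup}, \eqref{err} and Bernstein's inequality, \eqref{hyp} now holds with $r$ replaced by $\min(\sigma,\ r+\sigma-\frac32-\delta')$. Since $\sigma-\frac32-\delta'>0$, we reach $r=\sigma$ after finitely many steps. Using \eqref{err} with $r=\sigma$, together with $\|\1_Nu\|_{\ell^2}\lesssim N^{-\sigma}$, we get
\[
\big|y_N^{\ell,\varphi}(u)-y_N^{\ell,\varphi}(w^N)\big|\lesssim N^{2s+\alpha-1}N^{-\sigma}N^{1-2\sigma+\delta'}\le N^{2-s+3\eps+\delta'}.
\]
The last exponent is negative.
\end{proof}

\subsection{The conditional covariance}
Let $\Gamma(t)=UC_0U^*-C_0$ and $\gamma_N^{\ell,\varphi}(t)=\tr_N^{\ell,\varphi}\Gamma(t)$. Let $(e_n)$ be the standard basis of $\ell^2$. By \eqref{Ub}, we have $\|\1_NUe_n\|_{\ell^2}\lesssim_aN^{-\delta a}$ for $n\le K$ and every $a$, and $\|Ue_n\|_{\ell^2}\lesssim1$ for all $n$. Therefore
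\[
\operatorname{trace}\big(\1_NU(1-\Pi)C_0U^*\1_N\big)\lesssim N^{2-4s}.
\]
Together with \eqref{wick}, this gives
\begin{equation}\label{mean}
\E\big[y_N^{\ell,\varphi}(w^N(t))\,\big|\,\cF_K\big]=\gamma_N^{\ell,\varphi}(t)+O(N^{1+\alpha-2s}).
\end{equation}

\begin{lem}\label{covlem}
The functions $\gamma_N^{\ell,\varphi}$ are bounded on $I$, uniformly in $N$ and $\ell$. On $\{\phi\in X_{R,I}\}$, let $V=f'(\Phi(t)\phi)$. Then, for fixed $\ell$ and uniformly on $I$,
\begin{multline}\label{kin}
N^{-\alpha}\p_t\gamma_N^{\ell,\varphi_0}=ic\ell\,\gamma_N^{\ell,\xi^\alpha\varphi_0}
+iN^{-\alpha}\sum_nV_n\Big[(\ell+n)\gamma_N^{\ell-n,\varphi_0}+n\gamma_N^{\ell-n,\xi\varphi_0'}\Big]\\
+i(2s+1)\ell V_\ell\int\xi^{-2s}\varphi_0\,d\xi+o(1).
\end{multline}
\end{lem}

\begin{proof}
Write $T=T_{V^N}$ and $d(k,k')=k\,k'^{-2s}-k'k^{-2s}$. We have
\begin{equation}\label{Geq}
\p_t\Gamma=\cA\Gamma+\Gamma\cA^*+\Sigma,\qquad\Sigma_{kk'}=id(k,k')T_{kk'},\qquad\Gamma(0)=0 .
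\end{equation}

\emph{Step 1: the size of $\Gamma$.} Let $m(k)=k^s\min(k/N,N/k)$, and let $\|X\|_m$ be the Hilbert--Schmidt norm of $mXm$. By \eqref{Ub}, $\|U(t,\tau)XU(t,\tau)^*\|_m\lesssim\|X\|_m$. Direct summation shows that
\begin{equation}\label{HS}
|X_{kk'}|\lesssim k^{-2s-\alpha}|x_{k-k'}|\1_{k\sim k'}\quad\Longrightarrow\quad\|X\|_m\lesssim N^{\frac12-\alpha}\|x\|_{\ell^2}.
\end{equation}
We claim that $\|\Gamma\|_m\lesssim N^{\frac12-\alpha}$. If $\alpha=0$, this follows from Duhamel's formula and \eqref{HS}, because $|d|\lesssim k^{-2s}|k-k'|$.

If $\alpha>0$, we perform a normal form. Let $b=d/(\omega(k)-\omega(k'))$. As in \eqref{qbound}, we have $|b|+k|\nabla b|\lesssim k^{-2s-\alpha}$ for comparable $k,k'\ge k_0$, where $k_0$ depends only on $\omega$. Set
\[
B_{kk'}=-\1_{k\ne k'}\1_{k,k'\ge k_0}\,b(k,k')T_{kk'} .
\]
Then $\cA B+B\cA^*=-\Sigma+\Sigma^0+\cK$. Here $\Sigma^0$ consists of the finitely many nonzero entries of $\Sigma$ with $\min(k,k')<k_0$, and
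\[
\cK_{kk'}=ik(TB)_{kk'}-ik'(BT)_{kk'} .
\]
Duhamel's formula becomes
\[
\Gamma(t)=B(t)-UB(0)U^*+\int_0^tU(t,\tau)\big(\cK+\Sigma^0-\p_\tau B\big)U(t,\tau)^*\,d\tau .
\]
The matrices $B$, $\p_\tau B$ and $\Sigma^0$ are controlled by \eqref{Vb} and \eqref{HS}.

The entry $\cK_{kk'}$ vanishes unless $k\sim k'$. It is a sum, over $\ell_1+\ell_2=k-k'$ with $\ell_2\ne0$, of $V^N_{\ell_1}V^N_{\ell_2}$ times a coefficient. When $k\ge2k_0$ and $|\ell_1|+|\ell_2|\ll k$, all cut-offs equal $1$, and the coefficient is
\[
-i\big[k\,b(k'+\ell_2,k')-k'\,b(k,k'+\ell_1)\big]=O\big(k^{-2s-\alpha}(|\ell_1|+|\ell_2|)\big).
\]
In the other cases $k\lesssim|\ell_1|+|\ell_2|$, and the same bound is trivial. So \eqref{HS} applies to $\cK$ with $\|x\|_{\ell^2}\lesssim1$, by \eqref{Vb}. This proves the claim.

By Cauchy--Schwarz it follows that, uniformly in $n$,
\begin{equation}\label{diag}
\sum_{k,\,k+n\in[N/4,4N]}|\Gamma_{k+n,k}|\lesssim N^{1-2s-\alpha}.
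\end{equation}
This gives the boundedness of $\gamma_N^{\ell,\varphi}$.

\emph{Step 2: the equation.} Apply $N^{-\alpha}\tr_N^{\ell,\varphi_0}$ to \eqref{Geq}, and write $\xi=k/N$. By \eqref{H},
\[
\omega(k+\ell)-\omega(k)=c\ell N^\alpha\xi^\alpha+o(N^\alpha).
\]
With \eqref{diag}, this gives the first term of \eqref{kin}. We also have $d(k+\ell,k)=(2s+1)\ell k^{-2s}(1+o(1))$, and $V^N\to V$ in $L^2$ uniformly on $I$. So the contribution of $\Sigma$ is a Riemann sum for the last term.

After a shift of the index $k$, the terms of \eqref{Geq} containing both $T$ and $\Gamma$ give
\[
iN^{2s-1}\sum_nV_n^N\sum_ke(k,n)\,\Gamma_{k+\ell-n,k},
\]
where
\[
e(k,n)=\varphi_0(\tfrac kN)(k+\ell)\,\zeta(k+\ell,k+\ell-n)-\varphi_0(\tfrac{k-n}N)(k-n)\,\zeta(k,k-n).
\]
For large $N$, this coefficient is supported where $k$ and $k+\ell-n$ lie in $[N/4,4N]$. It is $O(1+|n|)$ by the mean value theorem. For fixed $n$, it equals $(\ell+n)\varphi_0(\xi)+n\xi\varphi_0'(\xi)+O(1/N)$. Finally, $\sum_{|n|>n_0}|n||V_n^N|\lesssim n_0^{\frac32-\sigma}$, and the same holds for $V$. Together with \eqref{diag}, these facts give the middle term of \eqref{kin}.
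\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thmB}]
Countably many pairs $(R,I)$ cover all data and all times of existence, so we may fix one. Let $K_j=N_j^{1-\delta}$. Since $K_{j+1}\ge N_j^2$, the sequence $w^{N_j}(t)$ is $\cF_{K_{j+1}}$-measurable. For fixed $t,\ell,\varphi$, the variables
\[
y_{N_j}^{\ell,\varphi}(w^{N_j}(t))-\E\big[y_{N_j}^{\ell,\varphi}(w^{N_j}(t))\,\big|\,\cF_{K_j}\big]
\]
are therefore martingale differences. They are bounded in $L^2$ by \eqref{wick}, so their Ces\`aro means tend to zero almost surely.

Combine this with Fubini's theorem, Lemma \ref{close} and \eqref{mean}. Almost surely on $\{\phi\in X_{R,I}\}$, for almost every $t\in I$ and all $\ell,\varphi$, we obtain
\begin{equation}\label{ces}
\frac1J\sum_{j\le J}y_{N_j}^{\ell,\varphi}(u(t))-M_J^{\ell,\varphi}(t)\to0,\qquad\text{where }M_J^{\ell,\varphi}=\frac1J\sum_{j\le J}\gamma_{N_j}^{\ell,\varphi}.
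\end{equation}
Fix such a sample with $\phi\ne0$, and let $E=\{t\in I:u(t)\in G\}$.

By Lemma \ref{covlem} and a diagonal argument, along a subsequence every $M_J^{\ell,\varphi}$ converges weak-$*$ in $L^\infty(I)$ to a limit $M^{\ell,\varphi}$. By \eqref{ces}, $M_J^{\ell,\varphi}\to0$ almost everywhere on $E$. Bounded convergence shows that all the $M^{\ell,\varphi}$ vanish almost everywhere on $E$.

Let $\iota=1$ if $\alpha=0$, and $\iota=0$ otherwise. Averaging \eqref{kin} and passing to the limit in the sense of distributions gives
\begin{multline*}
\iota\,\p_tM^{\ell,\varphi_0}=ic\ell M^{\ell,\xi^\alpha\varphi_0}+i\iota\sum_nV_n\Big[(\ell+n)M^{\ell-n,\varphi_0}+nM^{\ell-n,\xi\varphi_0'}\Big]\\
+i(2s+1)\ell V_\ell\int\xi^{-2s}\varphi_0\,d\xi .
\end{multline*}
If $\iota=1$, the right side is bounded. Then $M^{\ell,\varphi_0}$ is Lipschitz, and its derivative vanishes almost everywhere on its zero set. In both cases we conclude that $V_\ell(t)=0$ for all $\ell\ne0$ and almost every $t\in E$.

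At such a time, $f'(u(t))$ is constant in $x$. Since $f'$ is a nonconstant polynomial and $u(t)$ is continuous with zero mean, we get $u(t)=0$. Uniqueness then forces $\phi=0$, which was excluded. Hence $E$ is a null set.

The last assertion of the theorem follows from Fubini's theorem: $\mu_s(D_t\cap\Phi(t)^{-1}G)=0$ for almost every $t$.
\end{proof}

\appendix
\section{Approximation of the flow}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $u=\Phi(\cdot)u_0$. Let $\tilde u$ be $\Phi_N(\cdot)u_0$ in case (1), and $\Phi(\cdot)\pi_Nu_0$ in case (2). Put $S=S_N$ in case (1), and $S=\mathrm{Id}$ in case (2). The operator $S$ is self-adjoint, commutes with derivatives, and is bounded on $W^{1,\infty}$ uniformly in $N$.

Let $I'\subset I$ be the largest interval containing $0$ on which $\tilde u$ exists and $z=u-\tilde u$ satisfies $\|z\|_{W^{1,\infty}}\le1$. For large $N$ this bound holds strictly at $t=0$. The Kato--Ponce commutator estimate \cite{KP}, applied to $S\tilde u$, gives
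\[
\Big|\frac d{dt}\|\tilde u\|_{H^\sigma}^2\Big|=2\big|\langle S\tilde u,\p_xf(S\tilde u)\rangle_{H^\sigma}\big|\le C\big(\|\tilde u\|_{W^{1,\infty}}\big)\|\tilde u\|_{H^\sigma}^2 .
\]
Thus $\|\tilde u\|_{H^\sigma}\le R'$ on $I'$, where $R'$ depends only on $R$ and $I$.

Write $f(Su)-f(S\tilde u)=a\,Sz$, where $\|a\|_{W^{1,\infty}}\lesssim1$ on $I'$. Then
\[
\p_tz=i\omega(D)z+\p_xS(a\,Sz)+e,\qquad e=\p_x\big(f(u)-Sf(Su)\big).
\]
Integration by parts gives $|\langle Sz,\p_x(aSz)\rangle_{L^2}|\lesssim\|z\|_{L^2}^2$. In case (1), $z(0)=0$ and $\|e\|_{L^2}\lesssim N^{1-\sigma}$. In case (2), $e=0$ and $\|z(0)\|_{L^2}\lesssim N^{-\sigma}$. Gronwall's inequality gives the stated $L^2$ bounds on $I'$.

Interpolating these bounds with the $H^\sigma$ bound, we get $\|z\|_{W^{1,\infty}}\le\frac12$ on $I'$ for $N\ge N_0$. By continuity and the continuation criterion, $I'=I$.
\end{proof}

\end{document}
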